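\documentclass{amsart}
\usepackage{amsmath,amssymb}

\def\Q{{\mathbb Q}}
\def\C{{\mathbb C}}
\def\A{{\mathbb A}}
\def\P{{\mathbb P}}
\def\Gm{{\mathbb G_m}}
\def\M{{\mathcal M}}
\def\cG{{\mathcal G}}
\def\U{{\mathcal U}}
\def\cN{{\mathcal N}}
\def\cO{{\mathcal O}}
\def\fu{{\mathfrak u}}
\def\fn{{\mathfrak n}}
\def\bE{{\mathbf E}}
\def\bK{{\mathbf K}}
\def\bM{{\mathbf M}}
\def\bT{{\mathbf T}}
\def\DM{{\mathsf{DM}}}
\def\mot{{\mathrm{mot}}}

\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Grass}{Grass}

\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{corollary}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
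\theoremstyle{remark}
\newtheorem{remark}[equation]{Remark}

\begin{document}

\title{A Freeness Theorem for the Motivic Galois Group}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle
\tableofcontents

\section{Introduction}

The motivic Galois group $\cG$ of a subfield $k$ of $\C$ is the tannakian
fundamental group of Nori's category $\M$ of mixed motives over $k$. It sits in
an exact sequence
$$
1 \to \U \to \cG \to R \to 1,
$$
where $R$ is the proreductive group of pure motives and $\U$ is prounipotent.
The Lie algebra $\fu$ of $\U$ has a weight filtration with $\fu=W_{-1}\fu$. Its
generators are dual to the groups $\Ext^1_\M(\Q,V)$ and its relations to the
groups $\Ext^2_\M(\Q,V)$, where $V$ runs through the simple motives.

Two conjectures predict that there are few relations. When $k$ is a number
field, Beilinson's conjectures \cite{beilinson,jannsen:sheaves} say that mixed
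motives have cohomological dimension one, so that $\fu$ should be free. This is
false for larger fields, where Steinberg symbols give relations. For an
arbitrary field, Goncharov's \emph{freeness conjecture}
\cite{goncharov:galois,goncharov:config} says that in the Lie algebra of mixed
Tate motives the ideal of elements of weight less than $-2$ is
free.\footnote{For us $\Q(1)$ has weight $-2$. Goncharov gives it degree $-1$
and writes this ideal as $L_{\le -2}$.} This is the source of his
polylogarithmic complexes. He proposed a variant for mixed elliptic motives in
\cite{goncharov:elliptic}, and there is a profinite counterpart due to Bogomolov
\cite{bogomolov}.

Goncharov's assertion makes sense for the Lie algebra of \emph{all} mixed
motives. Our main result, Theorem~\ref{thm:main}, is that it is true there:
\begin{quote}
\emph{For every subfield $k$ of $\C$, the ideal $W_{-3}\fu$ is a free
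pronilpotent Lie algebra.}
\end{quote}
So $\U$ is an extension of a group of nilpotency class at most two by a free
prounipotent group. No conjecture on algebraic cycles is assumed. The same
conclusion holds for the Mumford--Tate group of the mixed Hodge structures that
come from varieties over $k$, and for the Zariski closure of the Galois action
on their $\ell$-adic cohomology. These and other consequences are derived in
Section~\ref{sec:consequences}.

For number fields, the theorem establishes the freeness predicted by Beilinson
for the ideal $W_{-3}\fu$, but not for $\fu$ itself. It does not imply the
mixed Tate case of Goncharov's conjecture, which concerns a quotient of $\fu$.
For general $k$, the only step of the weight filtration whose freeness remains
undecided is $W_{-2}\fu$ (Remark~\ref{rem:sharp}).

We prove the theorem by showing that $H^2(\cN,\Q)=0$, where $\cN$ is the
subgroup with Lie algebra $W_{-3}\fu$. Part~\ref{part:vanishing} takes place in
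Voevodsky's category. A motivic cohomology class of a smooth affine pair, whose
degree exceeds the dimension by two, can be moved off the boundary. It then
factors through a cycle which is homologically trivial by Artin vanishing
(Section~\ref{sec:support}). This cycle is annihilated by a class on another
smooth affine pair which has so few weights that, to $\cN$, the class looks like
a split injection (Section~\ref{sec:kill}). It follows that cup products of
certain \emph{special} extensions vanish on $\cN$. In Part~\ref{part:free} we
show that every extension of $\Q$ by an $\cN$-module is a pushout of a special
one. Thus we never need to know that $\Ext$ groups of Nori motives agree with
motivic cohomology.

Earlier freeness theorems concern much smaller categories. Deligne and Goncharov
\cite{dg} deduce from Borel's work that the Lie algebra of mixed Tate motives
over a number field is free, and Kupers, Rudenko and Sierra \cite{krs} have
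recently described it by multiple polylogarithms. Beyond the Tate case, Brown
\cite{brown} showed that his zeta and modular elements generate a free
subalgebra of the Lie algebra of mixed modular motives. The unipotent radicals
of individual motives are studied by Eskandari and Murty \cite{em}. The
expectation that higher extensions are generated by homologically trivial cycles
appears, for Chow groups and conditionally, in work of Jannsen
\cite{jannsen:equiv}. To our knowledge, no term $W_{-m}\fu$ was previously known
to be free, for any field $k$.

\subsection{Notation and Conventions}

\subsubsection{Varieties}
The field $k\subseteq\C$ is fixed. Varieties are quasi-projective over $k$ and
may be reducible. A \emph{pair} $(X,A)$ consists of a variety and a closed
subvariety. The product of two pairs is
$$
(X,A)\times(X',A')=(X\times X',\,A\times X'\cup X\times A').
$$
A smooth divisor may be disconnected or empty. Chow groups have rational
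coefficients.

\subsubsection{Groups}
Representations of an affine group are finite dimensional unless we say
otherwise. Its cohomology groups are the Yoneda $\Ext$ groups of its category of
representations. Objects of $\M$ are identified with representations of $\cG$ by
the Betti realization.

\section{Preliminaries}

\subsection{Prounipotent groups}

The cohomology of a prounipotent group over a field $F$ of characteristic zero
is the continuous cohomology of its Lie algebra. We call the group \emph{free}
when its Lie algebra is a free pronilpotent Lie algebra. We use the following
standard criterion; see \cite[\S2.3]{hain} and \cite{lm}.

\begin{proposition}
\label{prop:free}
A prounipotent group $N$ is free if and only if $H^2(N,F)=0$. In this case
$H^j(N,V)=0$ for all $j\ge2$ and all $V$, and every closed subgroup of $N$ is
free. \qed
\end{proposition}

We also need an elementary fact about unipotent groups.

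\begin{lemma}
\label{lem:retract}
If $N$ is a closed subgroup of a unipotent algebraic group $G$ over $\Q$, there
is a morphism of varieties $G\to N$ that commutes with left translation by $N$.
\end{lemma}

\begin{proof}
There is a chain of subalgebras from the Lie algebra of $N$ to that of $G$, each
an ideal of codimension one in the next. Let $x_1,\dots,x_r$ span the successive
quotients. Then $(n,t)\mapsto n\exp(t_1x_1)\cdots\exp(t_rx_r)$ is an isomorphism
$N\times\A^r\to G$. Compose its inverse with the projection to $N$.
\end{proof}

\subsection{Nori motives}
\label{sec:nori}

Our reference is \cite[Ch.~9--10]{hms}. The category $\M$ is a neutral tannakian
category over $\Q$. It contains an object $H^n(X,A)$ for every pair. As a
consequence of the basic lemma of Beilinson and Nori \cite{nori}, it is
generated, as a tannakian category, by the $H^d(Y,Z)$ with $Y$ affine of
dimension at most $d$ \cite[\S9.2]{hms}.

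Every object of $\M$ has a weight filtration, and morphisms are strict for it.
Pure objects are semisimple. Let $W_{-m}\cG$ be the subgroup of $\cG$ that acts
trivially on $W_jM/W_{j-m}M$ for all $M$ and $j$. For $m\ge1$ it is normal and
prounipotent, with Lie algebra $W_{-m}\fu$. Set
$$
\cN=W_{-3}\cG,\qquad \fn=W_{-3}\fu .
$$
The only further property of $\cN$ used in the proof is that \emph{it acts
trivially on every motive whose weights lie among three consecutive integers.}

\subsection{Geometric motives}

Denote Voevodsky's category of geometric motives over $k$, with rational
coefficients, by $\DM$ \cite{voevodsky,cd}. It is a rigid tensor triangulated
category. Its objects are written in bold type, except for the Tate objects
$\Q(q)$ and the following. For a variety $X$, let $h(X)$ be the dual of the
motive of $X$. For an open or closed subvariety $A$, let $h(X,A)$ be the fiber
of $h(X)\to h(A)$. Motivic cohomology is
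$$
H^n_\mot(X,A;\Q(q))=\Hom_\DM\big(\Q,h(X,A)(q)[n]\big).
$$
When $X$ is smooth, $H^{2q}_\mot(X;\Q(q))=CH^q(X)$.

We use homotopy invariance, Zariski excision and the K\"unneth formula for pairs
without comment. We also use \emph{proper excision}: if $(X,A)$ is a pair and
$\pi:X'\to X$ is proper and an isomorphism over $X-A$, then $h(X,A)\cong
h(X',\pi^{-1}A)$.

There is an exact tensor functor $\DM\to D^b(\M)$, due to Nori; see
\cite[\S10.1]{hms}, \cite{cg} and \cite{tubach}. The cohomology objects of the
image of $\bK$ are denoted by $H^n(\bK)$. For a pair,
$H^n(h(X,A))=H^n(X,A)$.

\subsection{Normal crossings}

A \emph{triple} $(X;A,B)$ of dimension $d$ consists of a smooth projective
variety $X$ of pure dimension $d$ and two divisors whose sum $A+B$ is a reduced
divisor with simple normal crossings. Set
$$
h(X;A,B)=h(X-A,\,B-A)
$$
and denote its cohomology by $H^n(X;A,B)$. If $D$ is a smooth divisor that meets
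$A+B$ transversally, we abbreviate $(D;A\cap D,B\cap D)$ to $(D;A,B)$. Note that
$X-A$ is affine as soon as $A$ contains an ample divisor.

\begin{lemma}
\label{lem:triples}
Let $(X;A,B)$ be a triple of dimension $d$.
\begin{enumerate}
\item[(i)] The dual of $h(X;A,B)$ is $h(X;B,A)(d)[2d]$.
\item[(ii)] For $D$ as above, there are exact triangles
\begin{gather*}
h(X;A,B+D)\to h(X;A,B)\to h(D;A,B),\\
h(D;A,B)(-1)[-2]\to h(X;A,B)\to h(X;A+D,B).
\end{gather*}
\item[(iii)] The group $H^n(X;A,B)$ vanishes if $X-A$ is affine and $n>d$, and
also if $X-B$ is affine and $n<d$.
\item[(iv)] If $A$ is a sum of $a$ smooth divisors and $B$ is a sum of $b$
smooth divisors, the weights of $H^n(X;A,B)$ lie in $[n-b,n+a]$.
\end{enumerate}
\end{lemma}

\begin{proof}
Assertion (i) is Poincar\'e duality for relative motives
\cite[Part~I, Ch.~IV]{levine:motives}. The first triangle in (ii) follows from
excision, and the second is obtained from it by duality. The first half of (iii)
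is Artin's vanishing theorem, and the second half is its dual. Assertion (iv)
follows from (ii) by induction on $a+b$.
\end{proof}

\part{Motivic Cohomology of Affine Varieties}
\label{part:vanishing}

\section{Affine Motives}

\begin{definition}
An object of $\DM$ is \emph{affine} if it is isomorphic to $h(X,A)(q)[n]$, where
$(X,A)$ is a pair with $X$ smooth and affine, $q$ is an integer, and $n\ge\dim
X$. An object $\bK$ is \emph{piecewise affine of length at most $\ell$} if
either $\bK=0$, or $\ell\ge1$ and there is an exact triangle
$$
\bK'\to\bK\to\bK''\to\bK'[1]
$$
with $\bK''$ affine and $\bK'$ piecewise affine of length at most $\ell-1$.
\end{definition}

The unit object $\Q$ is affine. The affine objects are closed under Tate twists
and tensor products. So tensoring with an affine object does not increase
length. By the octahedral axiom, the piecewise affine objects are closed under
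extensions, and therefore also under tensor products.

If $\bK$ is piecewise affine, then $H^j(\bK)=0$ for $j>0$ by Artin vanishing.
Its image in $D^b(\M)$ thus maps canonically to $H^0(\bK)$, so a morphism
$\xi:\Q\to\bK[j]$ has a class
$$
[\xi]\in\Ext^j_\M\big(\Q,H^0(\bK)\big)=H^j\big(\cG,H^0(\bK)\big).
$$
If $\xi':\Q\to\bK'[j']$ is another such morphism, then
\begin{equation}
\label{eqn:cup}
H^0(\bK\otimes\bK')=H^0(\bK)\otimes H^0(\bK')
\quad\text{and}\quad
[\xi\otimes\xi']=\pm[\xi]\cup[\xi'].
\end{equation}

\begin{definition}
A morphism $u:\Q\to\bT$ is \emph{admissible} if $\bT$ is affine and
$[u]:\Q\to H^0(\bT)$ has an $\cN$-equivariant left inverse.
\end{definition}

The identity of $\Q$ is admissible. By (\ref{eqn:cup}), so is the tensor product
of two admissible morphisms.

\section{Moving Classes off the Boundary}
\label{sec:support}

In this section we show that a class of degree two with values in an affine
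object comes from an algebraic cycle of large codimension. As in Levine's
treatment of higher Chow groups \cite{levine:chow}, supports are found in
relative $K_0$.

\subsection{Homotopy $K$-theory}

We need three facts about Weibel's homotopy $K$-theory $KH$.

(a) For every pair $(X,A)$ there is an isomorphism
$$
\ch:KH_n(X,A)\otimes\Q\longrightarrow\bigoplus_q H^{2q-n}_\mot(X,A;\Q(q)).
$$
It is natural in the pair and compatible with boundary maps and products. This
combines the representability of $KH$ by the spectrum $KGL$ \cite{cisinski} with
the decomposition of $KGL_\Q$ \cite{riou}, \cite[\S14, \S16]{cd}.

(b) Suppose that $X$ is affine and that $I$ is the ideal of $A$. The groups
$KH_n(X,A)$, and the groups $K_n(X,A)$ with $n\le0$, depend only on the
non-unital ring $I$. Set $\Omega I=t(t-1)I[t]$. This is the ideal of the pair
$(X,A)\times(\A^1,\{0,1\})$. The boundary maps identify $KH_0(I)$ with
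$KH_{-r}(\Omega^rI)$, and the natural maps from $K$ to $KH$ induce an
isomorphism
$$
\varinjlim_r K_{-r}(\Omega^rI)\cong KH_0(I).
$$
See \cite[Prop.~8.1.1]{ct} and \cite[\S5.1]{cortinas}.

(c) The ideal of $(X,A)\times(\Gm,\{1\})$ is $(s-1)I[s,s^{-1}]$. For $n\le0$,
multiplication by the unit $s$ defines a map
$$
K_{n-1}(I)\to K_n\big((s-1)I[s,s^{-1}]\big),
$$
which is compatible with multiplication by $s$ in $KH$. This is the map in
Bass's fundamental theorem \cite[III.4]{weibel}.

\subsection{Factoring through a cycle}

For a function $f$ on $X$, denote the open set where $f\neq0$ by $X_f$. The
following lemma is Danielewski's construction.

\begin{lemma}
\label{lem:double}
If $X$ is smooth and affine and $f\in\cO(X)$, then $h(X,X_f)$ is a direct
summand of $h(Z)$ for a smooth affine variety $Z$ of dimension $\dim X+1$.
\end{lemma}

\begin{proof}
Let $Z\subset X\times\A^2$ be defined by $f(x)y=s(1-s)$. Let $Z_0$ be the
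complement of $\{f=0,\,s=1\}$ in $Z$, and $Z_1$ the complement of
$\{f=0,\,s=0\}$. These open sets cover $Z$, and $Z_0\cap Z_1$ is the inverse
image of $X_f$. The map
$$
X\times\A^1\to Z_0,\qquad (x,v)\mapsto(x,y,s)=\big(x,\,v(1-fv),\,fv\big)
$$
is an isomorphism, with inverse $v=s/f=y/(1-s)$. By the symmetry $s\mapsto1-s$,
also $Z_1\cong X\times\A^1$. So $Z$ is smooth of the stated dimension, and
$$
h(Z,Z_1)\cong h(Z_0,Z_0\cap Z_1)\cong h(X,X_f).
$$
The restriction $h(Z)\to h(Z_1)\cong h(X)$ is split by pullback along $Z\to X$.
Its fiber $h(Z,Z_1)$ is therefore a summand of $h(Z)$.
\end{proof}

\begin{proposition}
\label{prop:support}
If $\bK$ is affine, every morphism $\xi:\Q\to\bK[2]$ has a factorization
$$
\Q\overset{z}{\longrightarrow}h(Z)(q)[2q]\longrightarrow\bK[2],
$$
where $Z$ is a smooth affine variety with $\dim Z<2q$ and $z\in CH^q(Z)$.
\end{proposition}

\begin{proof}
By definition, $\xi$ is an element of some $H^m_\mot(X,A;\Q(q))$ with $X$ smooth
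and affine and
\begin{equation}
\label{eqn:excess}
m\ge\dim X+2.
\end{equation}
We have $h(\A^1,\{0,1\})=\Q[-1]$ and $h(\Gm,\{1\})=\Q(-1)[-1]$. So we may
multiply $(X,A)$ by the first of these pairs and replace $(m,q)$ by $(m+1,q)$,
or by the second and replace $(m,q)$ by $(m+1,q+1)$. Neither operation changes
$\bK$, and both preserve (\ref{eqn:excess}). The first raises $m-2q$ by one and
the second lowers it by one. We may therefore assume that $m=2q$.

By (a), after multiplying $\xi$ by a positive integer, we have $\xi=\ch(x)$ for
some $x\in KH_0(X,A)$. Choose $r$ such that $x$ comes from $K_{-r}(\Omega^rI)$,
and apply each of the two operations $r$ more times. We still have $m=2q$. Under
$\ch$, the maps in (b) and (c) correspond, up to sign, to the K\"unneth
isomorphisms just used. So we may now assume that $x$ comes from $K_0(X,A)$.

An element of $K_0(X,A)$ is represented by two finitely generated projective
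$\cO(X)$-modules $P$ and $Q$ and an isomorphism $\alpha:P/IP\to Q/IQ$. It is
zero if $\alpha$ lifts to an isomorphism \cite[II.2]{weibel}. Since $P$ is
projective, $\alpha$ lifts to a homomorphism $P\to Q$. The locus where this lift
is not an isomorphism is closed and disjoint from $A$. As $X$ is affine, there
is a function $f$ which vanishes on this locus and equals $1$ on $A$. Then $x$,
and hence $\xi$, restricts to zero on $(X_f,A)$. The exact triangle
$$
h(X,X_f)\to h(X,A)\to h(X_f,A)
$$
shows that $\xi$ factors through $h(X,X_f)(q)[2q]$. By Lemma~\ref{lem:double},
it factors through $h(Z)(q)[2q]$, where $Z$ is smooth and affine and $\dim
Z=\dim X+1<2q$.
\end{proof}

\section{Annihilating a Cycle}
\label{sec:kill}

The cycle in Proposition~\ref{prop:support} is homologically trivial, as
$H^{2q}(Z)=0$. We now annihilate it by an admissible morphism. The target of
this morphism has to be affine, and we need an upper bound on its weights. The
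next lemma, which uses Jouanolou's device \cite{jouanolou}, makes a triple
affine at the cost of a single weight.

\begin{lemma}
\label{lem:model}
Suppose that $(X;A,B)$ is a triple with $A$ smooth, and that $n\ge1$. Then there
are a triple $(X';A',B')$ of dimension $n$ and a morphism
$$
h(X;A,B)\to h(X';A',B')
$$
which is injective on $H^n$, such that $X'-A'$ is affine and $A'$ is a sum of
two smooth divisors.
\end{lemma}

\begin{proof}
Embed $X$ in $\P^r$ with $r\ge n$. Set $X_1=X\times\check\P^r$, and let
$L\subset X_1$ be the incidence divisor. It is ample and smooth over $X$, and
its complement is an $\A^r$-bundle over $X$. Set $A_1=A\times\check\P^r+L$ and
$B_1=B\times\check\P^r$. Then $h(X;A,B)\cong h(X_1;A_1,B_1)$. This triple has
all the required properties, except that its dimension may exceed $n$.

If it does, let $D$ be a general hyperplane section of $X_1$. By
Lemma~\ref{lem:triples}(iii), $H^n(X_1;A_1,B_1+D)=0$. So restriction to
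$(D;A_1,B_1)$ is injective on $H^n$. The new triple inherits the other
properties and has smaller dimension. Repeat until the dimension is $n$.
\end{proof}

\begin{proposition}
\label{prop:kill}
If $Z$ is a smooth affine variety with $\dim Z<2q$ and $z\in CH^q(Z)$, there is
an admissible morphism $u:\Q\to\bT$ with $z\otimes u=0$ in $\DM$.
\end{proposition}

\begin{proof}
We may assume that $z\neq0$, so that $Z$ is non-empty and $q>0$.

We first pull $z$ back from a variety whose motive is a sum of Tate motives. The
Chern character $K_0(Z)\otimes\Q\to CH^\bullet(Z)$ is an isomorphism, and on an
affine variety every class in $K_0$ is the difference of a vector bundle and a
trivial bundle. So there is a vector bundle on $Z$, of constant rank $r$, whose
Chern character is $r+mz$ for some $m>0$. It is generated by its sections, and
so is the pullback of the universal quotient bundle along a morphism
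$\phi:Z\to\Grass$ to a Grassmannian.

The ring $CH^\bullet(\Grass)$ is generated by the components of the Chern
character of the universal bundle, and $z^2=0$ because $2q>\dim Z$. So the image
of $\phi^\ast$ is $\Q\cdot1\oplus\Q z$. Choose a homogeneous basis of
$CH^\bullet(\Grass)$ consisting of $1$, a class $c$ with $\phi^\ast c=z$, and
elements of $\ker\phi^\ast$. It decomposes $h(\Grass)$ as a sum of objects
$\Q(-i)[-2i]$. Let
$$
\pi:h(\Grass)(q)[2q]\to\Q
$$
be the projection onto the summand that corresponds to $c$.

A closed point of $Z$ gives a left inverse of the unit $1:\Q\to h(Z)$. It kills
$z$, because $q>0$. The complementary idempotent $\varpi$ of $h(Z)$ therefore
kills $1$ and fixes $z$. By checking on each summand of $h(\Grass)$, we obtain
\begin{equation}
\label{eqn:factor}
\varpi\circ\phi^\ast=z\circ\pi:\ h(\Grass)(q)[2q]\to h(Z)(q)[2q].
\end{equation}

Use $\phi$ and a closed embedding $Z\subset\A^n$, with $n>\dim Z$, to embed $Z$
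in $Y=\Grass\times\A^n$. Set $\bE=h(Y,Z)(q)[2q]$, and let $\epsilon$ be the
composite
$$
\bE\to h(Y)(q)[2q]=h(\Grass)(q)[2q]\overset{\pi}{\longrightarrow}\Q.
$$
Then $z\circ\epsilon=0$ by (\ref{eqn:factor}). The map $H^0(\epsilon)$ is
surjective, because $H^{2q}(Z)=0$. By rigidity, the dual morphism
$\epsilon^\vee:\Q\to\bE^\vee$ satisfies $z\otimes\epsilon^\vee=0$ and is
injective on $H^0$.

It remains to map $\bE^\vee$ to an affine object. Blow up $Z$ in $Y$. The
exceptional divisor is smooth. By resolution of singularities, there is a triple
$(X;B,A)$ with $A$ smooth such that $X-B$ is the blow-up and $A-B$ is its
exceptional divisor. Proper excision and Lemma~\ref{lem:triples}(i) give
$$
\bE^\vee\cong h(X;A,B)(p)[2p],\qquad p=\dim Y-q.
$$
Here $p>0$, as $c\neq0$ implies that $q\le\dim\Grass$. Apply
Lemma~\ref{lem:model} in degree $2p$, and set
$$
\bT=h(X';A',B')(p)[2p].
$$
This object is affine. Let $u$ be the composite $\Q\to\bE^\vee\to\bT$. Then
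$z\otimes u=0$, and $[u]$ is injective.

Since $A'$ is a sum of two smooth divisors, Lemma~\ref{lem:triples}(iv) shows
that $H^0(\bT)$ has weights $\le2$. So $H^0(\bT)/W_{-1}H^0(\bT)$ has weights in
$\{0,1,2\}$, and $\cN$ acts trivially on it. By strictness, the image of
$[u](1)$ in this quotient is non-zero. Any linear form on the quotient that
takes the value $1$ on this vector gives an $\cN$-equivariant left inverse of
$[u]$.
\end{proof}

\section{The Vanishing Theorem}

\begin{theorem}
\label{thm:vanishing}
If $\bK$ is piecewise affine and $\xi:\Q\to\bK[2]$ is a morphism in $\DM$, there
is an admissible morphism $u$ with $\xi\otimes u=0$. Consequently, $[\xi]$
restricts to zero in $H^2(\cN,H^0(\bK))$.
\end{theorem}

\begin{proof}
We prove the first assertion by induction on the length $\ell$ of $\bK$, the
case $\ell=0$ being trivial. Choose a triangle $\bK'\to\bK\to\bK''$ with $\bK''$
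affine and $\bK'$ of length at most $\ell-1$. Let $\xi'':\Q\to\bK''[2]$ be the
image of $\xi$. By Propositions~\ref{prop:support} and \ref{prop:kill}, there is
an admissible $u_1:\Q\to\bT_1$ with $\xi''\otimes u_1=0$. Then $\xi\otimes u_1$
lifts to a morphism
$$
\xi':\Q\to\bK'\otimes\bT_1[2].
$$
Because $\bT_1$ is affine, $\bK'\otimes\bT_1$ has length at most $\ell-1$. By
induction, $\xi'\otimes u_2=0$ for some admissible $u_2$. Take $u=u_1\otimes
u_2$.

By (\ref{eqn:cup}), the map $1\otimes[u]:H^0(\bK)\to H^0(\bK)\otimes H^0(\bT)$
kills $[\xi]$, where $\bT$ is the target of $u$. This map is a split injection
of $\cN$-modules, which gives the second assertion.
\end{proof}

\part{The Structure of the Motivic Galois Group}
\label{part:free}

Theorem~\ref{thm:vanishing} applies only to classes that come from piecewise
affine objects of $\DM$. In this part we show that these suffice to control all
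of the cohomology of $\cN$.

\section{Special Extensions}

\subsection{Tensor products}

\begin{definition}
An extension $0\to K\to E\to\Q\to0$ in $\M$ is \emph{special} if $K=H^0(\bK)$
for a piecewise affine $\bK$, and the class of the extension is $[e]$ for some
morphism $e:\Q\to\bK[1]$.
\end{definition}

Equivalently, the extension is obtained by applying $H^0$ to an exact triangle
$\bK\to\bE\to\Q$ with $\bK$ piecewise affine. The case $K=0$ is allowed.

\begin{lemma}
\label{lem:tensor}
If $E\to\Q$ and $E'\to\Q$ are special extensions, so is $E\otimes E'\to\Q$.
\end{lemma}

\begin{proof}
Choose triangles $\bK\to\bE\to\Q$ and $\bK'\to\bE'\to\Q$ as above. The objects
$\bE$ and $\bE'$ are piecewise affine, so $H^0(\bE\otimes\bE')=E\otimes E'$. The
fiber of the composite $\bE\otimes\bE'\to\bE'\to\Q$ is an extension of $\bK'$ by
$\bK\otimes\bE'$, and so is piecewise affine.
\end{proof}

For a surjection $E\to\Q$ of $\cN$-modules, let $S_E\subset E$ be the fiber over
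$1$. We regard it as an affine space over $\Q$ on which $\cN$ acts. The two
projections of $E\otimes E'$ induce an equivariant morphism
\begin{equation}
\label{eqn:product}
S_{E\otimes E'}\to S_E\times S_{E'}.
\end{equation}

\subsection{Accessible motives}

For $M$ in $\M$, denote the image of $\cN$ in $\GL(M)$ by $\cN(M)$. It is a
unipotent algebraic group, and $\cN$ acts on it by left translation.

\begin{definition}
A motive $M$ is \emph{accessible} if there are a special extension $E$ and an
$\cN$-equivariant morphism of varieties $S_E\to\cN(M)$.
\end{definition}

A motive on which $\cN$ acts trivially is accessible. By
Lemma~\ref{lem:retract}, $\cN(M)$ may be replaced in the definition by any
unipotent algebraic group that contains it.

\begin{lemma}
\label{lem:tannakian}
The accessible motives are closed under direct sums, tensor products, duals and
subquotients.
\end{lemma}

\begin{proof}
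Since $\cN(M\oplus M')$ is a subgroup of $\cN(M)\times\cN(M')$, closure under
direct sums follows from (\ref{eqn:product}). If $M'$ lies in the tannakian
category generated by $M$, then $\cN(M')$ is a quotient of $\cN(M)$. This gives
the remaining assertions.
\end{proof}

\begin{lemma}
\label{lem:extension}
Let $\bM'\to\bM\to\bM''$ be an exact triangle in $\DM$ whose terms have
cohomology only in degree $0$, equal to $M'$, $M$ and $M''$. Suppose that $\bM'$
and the dual of $\bM''$ are affine. If $M'$ and $M''$ are accessible, so is $M$.
\end{lemma}

\begin{proof}
The boundary map of the triangle is a morphism
$$
e:\Q\to(\bM'')^\vee\otimes\bM'[1].
$$
Up to sign, $[e]$ is the class of the extension
$$
0\to\underline{\Hom}(M'',M')\to E\to\Q\to0,
$$
where $E\subseteq\underline{\Hom}(M'',M)$ consists of the linear maps whose
composite with $M\to M''$ is a scalar. Since $(\bM'')^\vee\otimes\bM'$ is
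affine, $E$ is special. The variety $S_E$ is the space of linear sections of
$M\to M''$.

Let $G$ be the group of linear automorphisms $g$ of $M$ that preserve $M'$ and
induce an element $\bar g$ of $\cN(M'\oplus M'')$. It is unipotent and contains
$\cN(M)$. The kernel of $g\mapsto\bar g$ acts simply transitively on $S_E$. So,
for a fixed section $s_0$, the map $g\mapsto(\bar g,g\cdot s_0)$ is an
$\cN$-equivariant isomorphism of varieties
$$
G\cong\cN(M'\oplus M'')\times S_E.
$$
By Lemma~\ref{lem:tannakian}, there are a special extension $E'$ and an
equivariant morphism $S_{E'}\to\cN(M'\oplus M'')$. Combining it with
(\ref{eqn:product}) gives an equivariant morphism $S_{E'\otimes E}\to G$.
\end{proof}

Call a triple $(X;A,B)$ of dimension $d$ \emph{balanced} if $A=L+A_0$ and
$B=L'+B_0$, where $L$ and $L'$ are smooth ample divisors and $A_0$ and $B_0$ are
effective. Every triple of dimension $0$ is balanced. By
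Lemma~\ref{lem:triples}, if the triple is balanced, then $h(X;A,B)[d]$ and its
dual are both affine and have cohomology only in degree $0$.

\begin{proposition}
\label{prop:accessible}
Every motive is accessible.
\end{proposition}

\begin{proof}
We first treat $H^d(X;A,B)$ for a balanced triple of dimension $d$. Write $A_0$
and $B_0$ as sums of smooth divisors, and use induction on the total number $m$
of summands, for all $d$ at once. If $m=0$, the weights lie in $[d-1,d+1]$ by
Lemma~\ref{lem:triples}(iv), so $\cN$ acts trivially. If $m>0$, let $D$ be one
of the summands. According as $D$ belongs to $B_0$ or to $A_0$,
Lemma~\ref{lem:triples}(ii) gives one of the triangles
\begin{gather*}
h(D;A,B-D)[d-1]\to h(X;A,B)[d]\to h(X;A,B-D)[d],\\
h(X;A-D,B)[d]\to h(X;A,B)[d]\to h(D;A-D,B)(-1)[d-1],
\end{gather*}
where $A-D$ and $B-D$ are differences of divisors. In each case the outer
triples are balanced and have $m-1$ summands. Lemma~\ref{lem:extension}
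completes the induction.

By Lemma~\ref{lem:tannakian} and Section~\ref{sec:nori}, it remains to show that
$H^d(Y,Z)$ is a subquotient of the cohomology of a balanced triple when $Y$ is
affine of dimension at most $d$. Enlarge $Z$ to a closed subvariety $Z'$ such
that $\dim(Z'-Z)<d$ and $Y-Z'$ is smooth of pure dimension $d$ (or empty). By
Artin vanishing, $H^d(Z',Z)=0$, so $H^d(Y,Z')$ surjects onto $H^d(Y,Z)$. We may
thus assume that $Z=Z'\neq Y$.

By resolution of singularities, there are a triple $(X;A,B)$ of dimension $d$
and a proper morphism $\pi:X-A\to Y$ which is an isomorphism over $Y-Z$ and
satisfies $\pi^{-1}(Z)=B\cap(X-A)$. Then $H^d(Y,Z)=H^d(X;A,B)$. Let $L$ and $L'$
be general hyperplane sections of $X$, and consider the maps
$$
H^d(X;A,B)\longleftarrow H^d(X;A,B+L')\longrightarrow H^d(X;A+L,B+L').
$$
The cokernel of the first embeds in $H^d(L';A,B)$. By proper excision this group
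is $H^d(Y',Y'\cap Z)$, where $Y'=\pi(L'\cap(X-A))$. It vanishes, because $Y'$ is
affine of dimension less than $d$. The kernel of the second map is a quotient of
$H^{d-2}(L;A,B+L')(-1)$, which vanishes by Lemma~\ref{lem:triples}(iii). Since
$(X;A+L,B+L')$ is balanced, this completes the proof.
\end{proof}

\subsection{Extensions of $\cN$-modules}

Passing to a tensor power converts the polynomial maps just constructed into
linear ones.

\begin{corollary}
\label{cor:cofinal}
Let $V$ be a representation of $\cN$ and let $a\in H^1(\cN,V)$. Then there are a
piecewise affine $\bK$, a morphism $e:\Q\to\bK[1]$ and an $\cN$-equivariant
linear map $H^0(\bK)\to V$ which takes the restriction of $[e]$ to $a$.
\end{corollary}

\begin{proof}
Represent $a$ by an extension $0\to V\to F\to\Q\to0$ of $\cN$-modules. Since
$\cN$ is the inverse limit of the groups $\cN(M)$, it acts on $F$ through one of
them. The orbit map of a rational point of $S_F$ is an equivariant morphism
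$\cN(M)\to S_F$. So Proposition~\ref{prop:accessible} provides a special
extension $E$ and an equivariant morphism $\varphi:S_E\to S_F$.

Choose $r\ge1$ at least as large as the degree of the polynomial map $\varphi$.
Homogeneous polynomials of degree $r$ on $E$ restrict bijectively to polynomials
of degree at most $r$ on $S_E$. So there is a unique linear map
$$
\Sym^rE\to F\quad\text{with}\quad x^r\mapsto\varphi(x)\ \text{ for all }x\in S_E.
$$
As these $x^r$ span $\Sym^rE$, the map is $\cN$-equivariant and commutes with
the projections to $\Q$. Composing it with $E^{\otimes r}\to\Sym^rE$ exhibits
$F$ as a pushout of $E^{\otimes r}$, which is special by Lemma~\ref{lem:tensor}.
\end{proof}

\section{Freeness}

\begin{theorem}
\label{thm:main}
For every subfield $k$ of $\C$, the subgroup $W_{-3}\cG$ of the motivic Galois
group of $k$ is a free prounipotent group. That is, $W_{-3}\fu$ is a free
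pronilpotent Lie algebra.
\end{theorem}

\begin{proof}
By Proposition~\ref{prop:free}, we have to show that $H^2(\cN,\Q)=0$. An element
$\xi$ of this group is represented by an exact sequence of $\cN$-modules
$$
0\to\Q\to F_1\to F_0\to\Q\to0.
$$
Let $V$ be the image of $F_1$ in $F_0$. Then $\xi$ is the Yoneda product of
classes
$$
a\in H^1(\cN,V)\quad\text{and}\quad a'\in\Ext^1_\cN(V,\Q)=H^1(\cN,V^\vee).
$$
Up to sign, it is therefore the image of $a\cup a'$ under the contraction
$V\otimes V^\vee\to\Q$.

By Corollary~\ref{cor:cofinal}, $a$ and $a'$ are images of the restrictions of
classes $[e]$ and $[e']$, where $e:\Q\to\bK[1]$ and $e':\Q\to\bK'[1]$ with $\bK$
and $\bK'$ piecewise affine. By (\ref{eqn:cup}), $\xi$ is then an image of the
restriction to $\cN$ of the class of
$$
e\otimes e':\Q\to\bK\otimes\bK'[2].
$$
Since $\bK\otimes\bK'$ is piecewise affine, this restriction vanishes by
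Theorem~\ref{thm:vanishing}. Hence $\xi=0$.
\end{proof}

\section{Consequences}
\label{sec:consequences}

\subsection{Subgroups and realizations}

The vanishing of $H^2(\cN,\Q)$ is preserved by extension of scalars. So the last
assertion of Proposition~\ref{prop:free} gives:

\begin{corollary}
\label{cor:subgroups}
If $F$ is a field of characteristic zero and $\cG'$ is a closed subgroup of
$\cG_F$, then $\cG'\cap\cN_F$ is free. \qed
\end{corollary}

In particular, $W_{-m}\fu$ and the $m$th term of the lower central series of
$\fu$ are free for all $m\ge3$. One can also take $\cG'$ to be the group of the
tannakian category of mixed Hodge structures generated by the $H^n(X,A)$, or the
Zariski closure of the image of $\Gal(\bar k/k)$ in $\cG(\Q_\ell)$. In both
cases the elements that lower weights by at least three form a free prounipotent
group. One does not need to know that these subgroups are as large as the Hodge
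and Tate conjectures lead one to expect.

\begin{corollary}
Any two linearly independent elements of $W_{-3}\fu$ freely generate a Lie
subalgebra. So does any finite subset of $W_{-3}\fu$ whose image in $H_1(\fu)$
is linearly independent.
\end{corollary}

\begin{proof}
The closed subalgebra $\mathfrak h$ generated by the given elements is free, and
they span $H_1(\mathfrak h)$. It suffices to see that they are independent
there. In the second case this is clear. In the first case, $\mathfrak h$ would
otherwise be free on at most one generator, and so have dimension at most one.
\end{proof}

Thus generators dual to independent classes in the groups $\Ext^1_\M(\Q,V)$,
with $V$ pure of weight at most $-3$, satisfy no relation among themselves,
however they are lifted to $W_{-3}\fu$.

\subsection{Higher extensions}

Set $\overline{\cG}=\cG/\cN$ and $\mathcal B=H^1(\cN,\Q)$. The latter is a union
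of finite dimensional representations of $\overline{\cG}$. It plays the part
that the higher Bloch groups play in Goncharov's complexes
\cite{goncharov:config}.

\begin{corollary}
For every pure motive $V$ there is a long exact sequence
\begin{multline*}
\cdots\to H^j(\overline{\cG},V)\to\Ext^j_\M(\Q,V)\\
\to H^{j-1}(\overline{\cG},\mathcal B\otimes V)
\to H^{j+1}(\overline{\cG},V)\to\cdots
\end{multline*}
If the weight of $V$ is less than $-2j-2$, then
$\Ext^j_\M(\Q,V)\cong H^{j-1}(\overline{\cG},\mathcal B\otimes V)$.
\end{corollary}

\begin{proof}
By Theorem~\ref{thm:main}, the Hochschild--Serre spectral sequence of $\cN$ in
$\cG$ has only two non-zero rows. This gives the exact sequence. Since $R$ is
proreductive,
$$
H^i(\overline{\cG},V)=\big[H^i(\fu/\fn)\otimes V\big]^R.
$$
The weights of $H^i(\fu/\fn)$ are at most $2i$, because $\fu/\fn$ has weights
$-1$ and $-2$. So under the weight hypothesis this group vanishes for $i=j$ and
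$i=j+1$.
\end{proof}

\begin{remark}
\label{rem:sharp}
Some restriction on the weights is necessary. Take $k=\Q(x,y)$, where $x$ and
$y$ are algebraically independent. The product of the Kummer extensions of $x$
and $y$ is an element of $\Ext^2_\M(\Q,\Q(2))$. Its $\ell$-adic realization
restricts to a non-zero class on the inertia group $\widehat{\mathbb Z}(1)^2$ of
the coordinate axes at the origin. So $W_{-1}\fu=\fu$ is not free for this
field.

We do not know whether $W_{-2}\fu$ is always free. The bound $-3$ was used
twice: for the motive $H^0(\bT)$ in Proposition~\ref{prop:kill}, and for the
motives $H^d(X;L,L')$ that begin the induction in
Proposition~\ref{prop:accessible}.
\end{remark}

\end{document}
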